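\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rema}[teo]{Remark}
\newcommand{\co}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{Invariance of the ramification filtrations\\
of local fields with imperfect residue fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discrete valuation field with imperfect residue field.
We prove that the two ramification filtrations of Abbes and Saito are determined
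by the absolute Galois group of $K$, as a profinite group, if and only if $K$ has
characteristic zero. In that case the group determines the field as well.
The proof rests on norms from elementary abelian $p$-extensions and on Kummer theory.
\end{abstract}

\section{Introduction}

Let $G_K$ be the absolute Galois group of a complete discrete valuation field $K$
of residue characteristic $p>0$. Abbes and Saito \cite{AS} attach to the valuation
ring of $K$ two filtrations $(G_K^a)$ and $(G^a_{K,\log})$ of $G_K$ by closed normal
subgroups. Part of their main result is that these filtrations are functorial
in the field. If $K'/K$ is a finite separable extension of ramification index $m$,
and $\alpha:G_{K'}\to G_K$ is the induced open injection, then for every rational $a>0$:
\begin{itemize}
\item[(i)] $\alpha(G_{K'}^{ma})\subset G_K^a$, with equality if the image of
$\alpha$ contains the inertia group;
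\item[(ii)] $\alpha(G_{K',\log}^{ma})\subset G_{K,\log}^a$, with equality if the
image of $\alpha$ contains the wild inertia group.
\end{itemize}

Suppose that $K$ has characteristic zero and an imperfect residue field.
We show that the filtrations are then functorial in the \emph{group}.
\begin{itemize}
\item[1)] Properties (i) and (ii) hold for every complete discrete valuation field
$K'$ and every open injection of profinite groups $\alpha:G_{K'}\to G_K$.
In particular, the normal subgroups $G_K^a$ and $G^a_{K,\log}$ are characteristic.
\item[2)] Every such $\alpha$ comes from an embedding of fields.
In particular, $G_K$ determines $K$.
\end{itemize}
No further condition is imposed on the residue field. It may be separably closed,
and its $p$-rank may be infinite. In characteristic $p$, on the contrary, $G_K$
always has an automorphism that preserves neither filtration. So the question
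whether the filtrations are intrinsic is answered for all imperfect residue fields.

The work that followed \cite{AS} describes the graded pieces of the filtrations
\cite{AS2,Sa1,Sa2}, proves integrality results for conductors \cite{Xi,Sa2}, and
characterizes the filtrations by their behavior under extensions of valued fields
\cite{Sa3}. There the valued field is part of the data. For finite residue fields
it cannot be forgotten. Indeed, non-isomorphic $p$-adic fields may have isomorphic
absolute Galois groups \cite{JR}, whereas the \emph{filtered} group determines the
field, by theorems of Mochizuki \cite{Mo} and Abrashkin \cite{Ab}. These theorems
are the closest published results to 2). Murotani \cite{Mu} recovers various invariants of a
higher local field from its Galois group, and Minamide and Tsujimura \cite{MT}
prove slimness and related properties of $G_K$ for general residue fields.

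We outline the proof. Its plan is borrowed from \cite{Mo}: one first recovers the
completed algebraic closure $C$ as an additive topological Galois module, and then
its multiplication. For a finite extension $L$ of $K$, Kummer theory and the logarithm
exhibit the additive group of $L$ inside Galois cohomology. The difficulty is to
locate the lattice $\co_L$, with an error that does not depend on $L$. This is
where Mochizuki uses the ramification filtration. We use instead the group $\cN_L$
of elements of the $p$-adic completion of $L^\times$ that are norms from all totally
ramified elementary abelian $p$-extensions of $L$. The main point of the paper is that
\[
p^5\co_L\subset\log \cN_L\subset \co_L
\]
as soon as the residue field is imperfect (Section \ref{norms}). In Section
\ref{types}, we show that total ramification can be read from the Galois group.
In Section \ref{endo}, we identify $L$ with the ring of continuous additive
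$G_L$-endomorphisms of $C$. For finite residue fields this identification is due to
Fontaine \cite{Fo}. Our argument for it is suggested by Hyodo's description of
$H^1(G_L,C(1))$ by differential forms \cite{Hy}. The characterization of the cyclotomic
character in Section \ref{invariance} follows an idea of Labute \cite{La}.
The counterexamples are in the Appendix.

\medskip
\noindent{\it Notation.}\
We fix a prime $p$. A \emph{local field} is a complete discrete valuation field.
For a local field $L$, we write $\co_L$, $\fm_L$, $F_L$ and $v_L$ for the valuation
ring, the maximal ideal, the residue field and the normalized valuation. We put
$U_L^j=1+\fm_L^j$ and $e_L=v_L(p)$. We fix separable closures $\Omega$ of $K$ and
$\Omega'$ of $K'$. Homomorphisms of profinite groups are continuous.

A finite extension is \emph{totally ramified} if its ramification index equals
its degree. It is \emph{elementary} if it is abelian with group killed by $p$.
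In residue characteristic $p$, a cyclic extension $E/L$ of degree $p$ is unramified,
totally ramified, or \emph{fierce}. The last term means that $F_E/F_L$ is purely
inseparable of degree $p$. The \emph{breaks} of a totally ramified Galois
$p$-extension $E/L$ are the integers $v_E(\sigma\pi_E/\pi_E-1)$, where $\sigma\neq1$
and $\pi_E$ is a uniformizer.

\section{The main statements}

We consider the following condition on a local field:
\begin{itemize}
\item[(H)] it has characteristic $0$, and its residue field is imperfect of
characteristic $p$.
\end{itemize}
If $L/K$ is finite, then $K$ satisfies (H) if and only if $L$ does.
The condition also passes to completions of unramified extensions.

\begin{teo}\label{main}
Let $K$ and $K'$ be local fields, one of which satisfies {\rm (H)}, and let
$\alpha:G_{K'}\to G_K$ be an injective homomorphism with open image. Then both fields
satisfy {\rm (H)}, the number $m=e_{K'}/e_K$ is an integer, and
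\[
\alpha(G_{K'}^{ma})\subset G_K^a,\qquad
\alpha(G_{K',\log}^{ma})\subset G_{K,\log}^a
\]
for all rational $a>0$. The first inclusion is an equality if the image of $\alpha$
contains the inertia group. The second is an equality if the image contains the wild
inertia group. If $\alpha$ is bijective, then $m=1$.
\end{teo}

\begin{cor}\label{iff}
Let $K$ be a local field with imperfect residue field of characteristic $p$.
The following conditions are equivalent:
\begin{itemize}
\item[$1)$] $K$ has characteristic $0$;
\item[$2)$] every automorphism of $G_K$ stabilizes all the $G_K^a$;
\item[$3)$] every automorphism of $G_K$ stabilizes all the $G_{K,\log}^a$.
\end{itemize}
If they hold, then every automorphism of the inertia group stabilizes $G_K^a$ and
$G_{K,\log}^a$ for all $a>0$.
\end{cor}

Theorem \ref{main} will be deduced from the following.

\begin{teo}\label{field}
Let $K$ be a local field satisfying {\rm (H)}, let $K'$ be any local field, and let
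$\alpha:G_K\to G_{K'}$ be an isomorphism. There is a unique isomorphism of fields
$\varphi:\Omega\to\Omega'$ such that $\alpha(\sigma)=\varphi\sigma\varphi^{-1}$
for all $\sigma\in G_K$. It maps $\co_K$ onto $\co_{K'}$.
\end{teo}

For residue fields of finite $p$-rank, the maximal pro-$p$ quotient is enough.
We denote by $K(p)$ the maximal pro-$p$ Galois extension of $K$.

\begin{teo}\label{prop-p}
Let $K$ and $K'$ be local fields that satisfy {\rm (H)}, contain $\mu_p$, and have
residue fields of finite $p$-rank. Every isomorphism
$\Gal(K(p)/K)\to\Gal(K'(p)/K')$ is induced by a unique isomorphism of fields
$K(p)\to K'(p)$, and preserves the images of both ramification filtrations.
\end{teo}

These statements are proved in Subsection \ref{proofs}.

\section{Norms from elementary extensions}\label{norms}

In this section, $L$ is a local field of characteristic $0$ with residue field $F$
of characteristic $p$, and $e=e_L$.

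\begin{lem}\label{cyclic}
Let $E/L$ be cyclic of degree $p$, with norm $N$.
\begin{itemize}
\item[{\rm (i)}] If $E/L$ is unramified, then $v_L(NE^\times)=p\Z$ and $NU_E^1=U_L^1$.
\item[{\rm (ii)}] Let $E/L$ be totally ramified with break $s$. Let $\pi_E$ be a
uniformizer and $\varpi=N\pi_E$. Then $NU_E^j\subset U_L^j$ for $1\leq j\leq s$, and
\[
N(1+a\pi_E^j)\equiv 1+a^p\varpi^j \pmod{\fm_L^{j+1}}
\qquad(a\in\co_L,\ 1\leq j<s).
\]
If $s=1$ and $F$ has no cyclic extension of degree $p$, then $NU_E^1=U_L^1$.
\item[{\rm (iii)}] If $E/L$ is fierce, then $v_L(NE^\times)=p\Z$ and $NU_E^1\subset U_L^2$.
\end{itemize}
In cases {\rm (ii)} and {\rm (iii)}, $N$ induces the map $x\mapsto x^p$ from
$F_E^\times$ to $F^\times$, and $N^{-1}(U_L^1)=U_E^1$.
If $F$ is imperfect, then $NE^\times\neq L^\times$ in all three cases.
\end{lem}

\begin{proof}
Statements (i) and (ii) are in \cite{Se1}, V, \S\S2--3, where the residue field is
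arbitrary. For the last part of (ii), recall from there that if $s=1$, then
$U_L^2\subset NU_E^1$, and the map $U_E^1/U_E^2\to U_L^1/U_L^2$ is $x\mapsto x^p-x$
in suitable coordinates.

In cases (ii) and (iii), the Galois group acts trivially on $F_E$. Hence
$Nw\equiv w^p$ and $\Tr\,w\equiv0$ modulo $\fm_E$, for $w\in\co_E$. The first
congruence gives the assertions on residues and on $N^{-1}(U^1_L)$. In case (iii),
a uniformizer $\pi$ of $L$ is one of $E$, and
$N(1+\pi w)\equiv1+\pi\Tr\,w\equiv1$ modulo $\pi^2$. Finally, a uniformizer is not
a norm in cases (i) and (iii), and a unit with residue outside $F^p$ is not a norm in
case (ii).
\end{proof}

\begin{lem}\label{tower}
Assume that $F$ is infinite. Let $\pi$ be a uniformizer of $L$, let $q>1$ be a power
of $p$, and let $s$ be an integer prime to $p$ with $1\leq s\leq e$. There is a totally
ramified elementary extension $E/L$ of degree $q$, whose only break is $s$, with a
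uniformizer $\pi_E$ such that $N_{E/L}\pi_E\in\pi U_L^1$. We have
$N_{E/L}U_E^j\subset U_L^j$ for $1\leq j\leq s$, and
\begin{equation}\label{leading}
N_{E/L}(1+a\pi_E^j)\equiv1+a^q\pi^j\pmod{\fm_L^{j+1}}
\qquad(a\in\co_L,\ 1\leq j<s).
\end{equation}
\end{lem}

\begin{proof}
Choose an additive subgroup $V\subset F$ of order $q$. The polynomial
$\prod_{b\in V}(X-b)$ is additive. Lift it to a monic polynomial
$P=\sum c_iX^{p^i}\in\co_L[X]$ of degree $q$. Let $x$ be a root of $P(X)-\pi^{-s}$
and put $E=L(x)$. As $v_L(x)=-s/q$, the extension $E/L$ is totally ramified of degree $q$.
We have
\[
P(x+Y)-\pi^{-s}=P(Y)+pR(x,Y),
\]
where $R\in\co_L[X,Y]$ has degree $<q$ in each variable. Since $s\leq e$, the
coefficients of $pR(x,Y)$ lie in $\fm_E$. By Hensel's lemma, the left hand side has
$q$ roots in $\co_E$, which lift the elements of $V$. So $E/L$ is Galois, and
$\sigma\mapsto(\sigma x-x \bmod \fm_E)$ is a bijection $\Gal(E/L)\to V$. It is a
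homomorphism because the Galois group acts trivially on $F_E=F$.

Choose integers $i,k$ with $qk-si=1$, and put $\pi_E=x^i\pi^k$. This is a uniformizer.
For $\sigma\neq1$ we have $v_E(\sigma x/x-1)=s$. As $p\nmid i$, the only break is $s$.
Moreover $N_{E/L}x=(-1)^{q+1}\pi^{-s}$. Thus $N_{E/L}\pi_E$ is $\pi$ if $p$ is odd, and
is $\pm\pi\in\pi U_L^1$ if $p=2$. Finally, $E/L$ is a tower of cyclic extensions of
degree $p$, each with break $s$ (\cite{Se1}, IV, \S1). The last assertions follow by
applying Lemma \ref{cyclic} (ii) to each step.
\end{proof}

\begin{lem}\label{different}
Let $E/L$ be an elementary extension such that $\Omega^1_{\co_E/\co_L}$ is generated
by $r$ elements. Then $\exp(p^{3r+2}\co_L)\subset N_{E/L}U_E^1$.
\end{lem}

\begin{proof}
We first show that the different $\fd$ of $E/L$ satisfies $v_L(\fd)\leq3re$.
Let $E_0/L$ be a subextension of degree $p$. Write $\co_{E_0}=\co_L[z]$, where $z$ is
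a uniformizer if $E_0/L$ is totally ramified, and lifts a generator of the residue
extension otherwise. In both cases $v_L(\sum_{i<p}a_iz^i)=\min_i v_L(a_iz^i)$ for
$a_i\in L$. So the minimal polynomial $f$ of $z$ satisfies
\[
v_L(f'(z))\leq v_L(pz^{p-1})\leq e+(p-1)/p.
\]
The numbers $v_L(\sigma z-z)$, for $\sigma\neq1$, are all equal. By \cite{AS},
Lemma 6.6, the non-logarithmic conductor of $E_0/L$ is therefore
$pv_L(f'(z))/(p-1)\leq2e+1\leq3e$. As $E$ is the composite of the fields $E_0$, its
conductor $c$ is also at most $3e$.

Write $\Omega^1_{\co_E/\co_L}\simeq\bigoplus_{i=1}^r\co_E/(d_i)$. By \cite{AS},
Proposition 7.3, we have $v_L(d_i)\leq c$. The algebra $\co_E$ is a complete
intersection over $\co_L$ (\cite{AS}, Lemma 7.1). Hence its different is generated by
the Jacobian determinant of a presentation (\cite{MR}, Appendix), that is, by
$d_1\cdots d_r$. This gives $v_L(\fd)\leq3re$.

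It follows that $\Tr_{E/L}\co_E\supset p^{3r}\co_L$. We conclude with the identity
$N_{E/L}\exp(p^2w)=\exp(p^2\Tr_{E/L}w)$ for $w\in\co_E$.
\end{proof}

For an abelian group $B$, put $B^\wedge=\varprojlim_nB/B^{p^n}$. We set
$A_L=(L^\times)^\wedge$ and $R_L=L^\times/U_L^1$. A uniformizer $\pi$ gives
$R_L=\pi^\Z\times F^\times$. This group has no $p$-torsion, and $U_L^1$ is $p$-adically
complete. So we have an exact sequence
\begin{equation}\label{exact}
1\longrightarrow U_L^1\longrightarrow A_L\longrightarrow
R_L^\wedge=\pi^{\Z_p}\times(F^\times)^\wedge\longrightarrow1,
\end{equation}
and $R_L^\wedge$ has no $p$-torsion.

\begin{defi}\label{admissible}
A set $\cE$ of elementary extensions of $L$ is \emph{$r$-admissible} if it contains
all the totally ramified ones, and if $\Omega^1_{\co_E/\co_L}$ is generated by $r$
elements for each $E\in\cE$. We then put
\[
\cN_L(\cE)=\bigcap_{E\in\cE}N_{E/L}A_E\subset A_L .
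\]
\end{defi}

The set of totally ramified elementary extensions is $1$-admissible.
If $[F:F^p]=p^d$, the set of all elementary extensions is $(d+1)$-admissible.
Indeed, $\Omega^1_{\co_E/\co_L}$ is generated by the differentials of a uniformizer
and of lifts of a $p$-basis of $F_E$.

\begin{prop}\label{lattice}
Assume that $F$ is imperfect and that $\cE$ is $r$-admissible. Then
$\cN_L(\cE)$ is an open subgroup of $U_L^1$, and
\[
p^{3r+2}\co_L\subset\log\cN_L(\cE)\subset\co_L .
\]
\end{prop}

\begin{proof}
By Lemma \ref{different}, $\cN_L(\cE)$ contains $\exp(p^{3r+2}\co_L)$.
Put $s=e$ if $p\nmid e$, and $s=e-1$ otherwise. Then $p\nmid s$ and $s\geq e/2$.
Since $k\geq2v_p(k)$ for all $k\geq 1$, we have $\log U_L^s\subset\co_L$.
So it is enough to prove that every $x\in\cN_L(\cE)$ lies in $U_L^s$.

Choose a uniformizer $\pi$, and a unit $t$ whose residue $\bar t$ is not in $F^p$.
Let $q>1$ be a power of $p$. The class of $\bar t$ in $F^\times/F^{\times q}$ has order
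$q$. Let $E_1$ and $E_2$ be the extensions of degree $q$ and break $s$ given by
Lemma \ref{tower} for the uniformizers $\pi$ and $t\pi$. Both belong to $\cE$.

The norm $R_{E_1}\to R_L$ sends $\pi_{E_1}$ to $\pi$, and is the $q$-th power on
$F^\times$. The same holds for $E_2$, with $t\pi$ in place of $\pi$. Hence the image
of $x$ in $R_L/R_L^q$ is both a power $\pi^i$ and a power $(t\pi)^j$. This forces
$\bar t^{\,j}\in F^{\times q}$, so $q\mid j$ and the image is trivial. As $q$ is
arbitrary, (\ref{exact}) shows that $x\in U_L^1$.

The norm maps $R_{E_i}^\wedge\to R_L^\wedge$ are injective, because
$(F^\times)^\wedge$ has no $p$-torsion. Therefore $x=N_{E_i/L}z_i$ with
$z_i\in U_{E_i}^1$, for $i=1,2$. Suppose that $j=v_L(x-1)$ is less than $s$.
By Lemma \ref{tower}, we have $v_{E_i}(z_i-1)=j$, and (\ref{leading}) gives
\[
x\equiv1+a^q\pi^j\equiv1+b^q(t\pi)^j\pmod{\fm_L^{j+1}}
\]
with units $a,b\in\co_L$. Again $\bar t^{\,j}\in F^{\times q}$, so $q\mid j$.
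This is absurd for $q>j$.
\end{proof}

\section{Recognizing totally ramified extensions}\label{types}

In this section, $L$ is a local field with residue field $F$, and $\ell$ is a prime
different from $p$ and from the characteristic of $F$. We assume that $L$ contains
$\mu_\ell$, and that it contains $\mu_p$ unless it has characteristic $p$.

\begin{defi}
Let $M/L$ be cyclic of degree $\ell$, with generator $\tau$, and let $D/M$ be cyclic
of degree $p$. The pair $(M,D)$ is \emph{special} if
\[
(\tau-1)H^1(G_M,\Fp)\subset{\rm cor}\,H^1(G_D,\Fp).
\]
\end{defi}

This depends only on the groups $G_D\subset G_M\subset G_L$. If the characteristic of
$L$ is not $p$, it means, by Kummer theory, that $\tau x/x\in N_{D/M}D^\times$ for all
$x\in M^\times$. If $M/L$ is totally ramified, then
\begin{equation}\label{tame}
\tau x/x\in\mu_\ell U_M^1\subset M^{\times p}U_M^1\qquad(x\in M^\times).
\end{equation}
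In that case the pair is special whenever $U_M^1\subset N_{D/M}D^\times$.

\begin{lem}\label{special}
Assume that $L$ satisfies {\rm (H)}. Let $(M,D)$ be a special pair such that $D/M$ is
not unramified. Then $M/L$ is totally ramified, and $D/M$ is totally ramified with
break $1$.
\end{lem}

\begin{proof}
Suppose that $M/L$ is unramified. Then $\tau$ acts non-trivially on $F_M$, hence on
$U_M^1/U_M^2$. So some norm lies in $U_M^1\setminus U_M^2$, and $D/M$ is not fierce
by Lemma \ref{cyclic}. Thus $D/M$ is totally ramified, and the same lemma gives
$\tau a/a\in F_M^p$ for all $a\in F_M^\times$. Choose $b\in F_M^p$ with $\tau b\neq b$,
and $t\in F\setminus F^p$. Since $F_M/F$ is separable, $t\notin F_M^p$. But
$c=(t+\tau b)/(t+b)$ lies in $F_M^p$ and is not $1$. Hence
$t=(cb-\tau b)/(1-c)\in F_M^p$, a contradiction.

So $M/L$ is totally ramified, and $\tau$ acts on $U_M^1/U_M^2\simeq F$ by a primitive
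$\ell$-th root of unity. Then $\tau-1$ is surjective on this group, and every class in
it contains a norm from $U_D^1$. By Lemma \ref{cyclic}, such norms give only the zero
class if $D/M$ is fierce, and only a line over $F^p$ if $D/M$ is totally ramified with
break at least $2$.
\end{proof}

\begin{prop}\label{criteria}
Let $E/L$ be cyclic of degree $p$.
\begin{itemize}
\item[$1)$] If $L$ does not satisfy {\rm (H)}, there is an $M$ such that $(M,EM)$ is special.
\item[$2)$] If $L$ satisfies {\rm (H)}, there is such an $M$ if and only if $E/L$ is unramified.
\item[$3)$] Assume that $L$ satisfies {\rm (H)} and that $F$ has no cyclic extension of
degree $p$. There exist special pairs $(M,D)$ with $D/M$ not unramified. For any such
pair, $E/L$ is totally ramified if and only if ${\rm cor}\,H^1(G_{EM},\Fp)$ has finite
image in $H^1(G_M,\Fp)/{\rm cor}\,H^1(G_D,\Fp)$.
\end{itemize}
\end{prop}

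\begin{proof}
Let $\pi$ be a uniformizer of $L$ and put $M_0=L(\pi^{1/\ell})$.

1) We take $M=M_0$. If $L$ has characteristic $p$, then ${\rm cd}_p\,G_M\leq1$,
so the corestriction is surjective in degree $1$ (\cite{Se2}, I, \S3.3 and II, \S2.2).
If $F$ does not have characteristic $p$, then $U_M^1\subset M^{\times p}$, and
(\ref{tame}) applies. It remains to treat the case where $L$ has characteristic $0$
and $F$ is perfect of characteristic $p$. Cup product with a character defining $E/L$
embeds $M^\times/N_{EM/M}(EM)^\times$ in ${\rm Br}(M)[p]$, compatibly with $\tau$.
Since ${\rm Br}(F)[p]=0$, Witt's theorem identifies ${\rm Br}(M)[p]$ canonically with
$H^1(G_F,\Z/p)$ (\cite{Se1}, XII, \S3). The action of $\tau$ on this group is trivial.

2) If $E/L$ is unramified, then $(M_0,EM_0)$ is special by Lemma \ref{cyclic} (i).
Suppose that $E/L$ is not unramified and that $(M,EM)$ is special. As $\ell\neq p$, the
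extension $EM/M$ is not unramified. By Lemma \ref{special}, $EM/L$ is totally ramified
and $EM/M$ has break $1$. But this break is $\ell$ times that of $E/L$, a contradiction.

3) By Lemmas \ref{special} and \ref{cyclic} (ii), the pairs in question are exactly
those where $M/L$ is totally ramified and $D/M$ is totally ramified with break $1$.
They exist by Lemma \ref{tower}. For such a pair, $N_{D/M}D^\times$ is generated by
$U_M^1$, the $p$-th powers of units, and a uniformizer. Hence
\[
M^\times/N_{D/M}D^\times\simeq F^\times/F^{\times p}.
\]
If $E/L$ is totally ramified, so is $EM/M$. The image of its norm group is then
generated by the norm of a uniformizer, and is finite. Otherwise $E/L$ is fierce, and
so is $EM/M$. The image is then $F_E^{\times p}/F^{\times p}$. This is a projective
space of dimension $p-1$ over the infinite field $F^p$.
\end{proof}

Given an isomorphism $\alpha:G_K\to G_{K'}$ and a field $K\subset L\subset\Omega$,
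we denote by $L'$ the fixed field of $\alpha(G_L)$.

\begin{cor}\label{total}
Let $\alpha:G_K\to G_{K'}$ be an isomorphism, where $K$ satisfies {\rm (H)}.
Assume that $K$ and $K'$ satisfy the hypotheses of this section for the same $\ell$.
Then $K'$ satisfies {\rm (H)}. Moreover, for $L/K$ finite, an elementary extension
$E/L$ is totally ramified if and only if $E'/L'$ is.
\end{cor}

\begin{proof}
The field $K$ has a totally ramified cyclic extension of degree $p$. Comparing 1) and
2) of Proposition \ref{criteria} for this extension, we see that $K'$ satisfies (H).

For the second assertion, we may assume that $[E:L]=p$. By 2), any isomorphism between
the Galois groups of two fields satisfying (H) and the hypotheses of this section
matches their unramified cyclic extensions of degree $p$. So we may assume that neither
$E/L$ nor $E'/L'$ is unramified. Applying the same remark to towers, we see that $\alpha$
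matches the maximal unramified pro-$p$ extensions of $L$ and $L'$. Replace $L$ and $L'$
by the completions of these extensions. This changes neither the degree nor the type
of $E/L$ and $E'/L'$. The residue fields now have no cyclic extension of degree $p$.
By the same remark again, $\alpha$ matches the special pairs $(M,D)$ with $D/M$ not
unramified. We conclude by 3).
\end{proof}

\section{Equivariant endomorphisms}\label{endo}

Let $L$ be a local field satisfying (H), let $\Omega$ be an algebraic closure of $L$,
and let $C$ be its completion. Let $\chi:G_L\to\Z_p^\times$ be the cyclotomic character.
We use two classical theorems.
\begin{itemize}
\item[(a)] For a closed subgroup $H\subset G_L$, the field $C^H$ is the closure of
$\Omega^H$ (\cite{Ax}).
\item[(b)] Let $L_1$ be a local field of characteristic $0$ with perfect residue field
of characteristic $p$. If $b$ lies in its completed algebraic closure and
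$\chi(\sigma)\sigma b=b$ for all $\sigma\in G_{L_1}$, then $b=0$ (\cite{Ta}, \S3.3).
\end{itemize}
Fix a generator $\varepsilon$ of $\varprojlim\mu_{p^n}(\Omega)$. For each unit $x$ of
$\co_L$, choose a compatible system $x^\flat$ of $p^n$-th roots of $x$, and define
$\kappa_x:G_L\to\Z_p$ by $\sigma x^\flat=\varepsilon^{\kappa_x(\sigma)}x^\flat$.
For $b\in C$, let $\partial b$ be the function $\sigma\mapsto\chi(\sigma)\sigma b-b$
on $G_L$. The operator $\partial$ is $L$-linear.

\begin{lem}\label{cocycle}
Let $t\in\co_L$ have its residue outside $F_L^p$, and put $u=1-t$.
\begin{itemize}
\item[{\rm (i)}] There is $b\in C$ such that $t\kappa_t+u\kappa_u=\partial b$.
\item[{\rm (ii)}] There is no $b\in C$ such that $\kappa_t=\partial b$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $J$ be the kernel of Fontaine's map $\theta:W(\co_C^\flat)\to\co_C$. It is
generated by the non-zero divisor $([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$
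(\cite{BMS}, Lemma 3.10 and Example 3.16). So the class $\omega$ of $[\varepsilon]-1$
is a basis of the $C$-vector space $(J/J^2)[1/p]$. For $c\in\Z_p$, the class of
$[\varepsilon^c]-1$ is $c\omega$. In particular $\sigma\omega=\chi(\sigma)\omega$.
The element $\beta=[t^\flat]+[u^\flat]-1$ lies in $J$. Write its class as $b\omega$.
The class of $\sigma\beta-\beta$ is then $\partial b(\sigma)\omega$. On the other hand,
\[
\sigma\beta-\beta=[t^\flat]([\varepsilon^{\kappa_t(\sigma)}]-1)
+[u^\flat]([\varepsilon^{\kappa_u(\sigma)}]-1)
\]
has class $(t\kappa_t(\sigma)+u\kappa_u(\sigma))\omega$.

(ii) Complete $t$ to a family $(t_i)$ lifting a $p$-basis of $F_L$. Adjoin to $L$ all
the roots that make up the systems $t_i^\flat$. The resulting field $L_1$ has the same
value group as $L$, and a perfect residue field. The function $\kappa_t$ vanishes on
$G_{L_1}$. If $\kappa_t=\partial b$, then (b), applied to the completion of $L_1$,
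gives $b=0$. So $\kappa_t=0$ and $t\in L^{\times p}$, which is false.
\end{proof}

\begin{prop}\label{scalar}
Let $\Sigma\subset\Omega$ be a Galois extension of $L$ that contains all the $p$-th
roots of each of its elements, and let $\widehat\Sigma$ be its completion. Every
continuous additive map $\lambda:\widehat\Sigma\to\widehat\Sigma$ commuting with
$\Gal(\Sigma/L)$ is the multiplication by an element of $L$.
\end{prop}

\begin{proof}
The map $\lambda$ is $\Q_p$-linear, and $\lambda(L)\subset L$ by (a). Let $t,u,b$ be
as in Lemma \ref{cocycle} (i). On $\Gal(\Omega/\Sigma)$ we have $\chi=1$ and
$\kappa_t=\kappa_u=0$. So $b\in\widehat\Sigma$ by (a). Let $x\in L$. Applying $\lambda$
to the values of $\partial(xb)=xt\kappa_t+xu\kappa_u$, we get
\[
\partial(\lambda(xb))=\lambda(xt)\kappa_t+\lambda(xu)\kappa_u .
\]
We eliminate $\kappa_u$:
\[
\partial\bigl(u\lambda(xb)-\lambda(xu)b\bigr)
=\bigl(u\lambda(xt)-t\lambda(xu)\bigr)\kappa_t .
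\]
The coefficient of $\kappa_t$ lies in $L$, so it is zero by Lemma \ref{cocycle} (ii).
Since $u=1-t$, this says that $\lambda(xt)=t\lambda(x)$.

The elements $t$ with residue outside $F_L^p$ form the complement of a proper subgroup
of $\co_L$. So they generate $\co_L$ additively, and $\lambda(x)=\lambda(1)x$ for all
$x\in L$. The same argument applies to every finite extension of $L$ in $\Sigma$.
The union of these extensions is dense in $\widehat\Sigma$.
\end{proof}

\begin{cor}\label{unique}
A field automorphism $\psi$ of $\Sigma$ that commutes with $\Gal(\Sigma/L)$ is the identity.
\end{cor}

\begin{proof}
It stabilizes $L$. By F.~K.~Schmidt's theorem, a field has at most one complete discrete
valuation. So $\psi$ preserves the valuation of $L$, hence that of $\Sigma$, and extends
continuously to $\widehat\Sigma$. By Proposition \ref{scalar}, it is the multiplication
by $\psi(1)=1$.
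\end{proof}

\section{Invariance of the filtrations}\label{invariance}

Let $K$ and $K'$ be local fields that satisfy (H) and contain $\mu_p$.
We treat two cases together.
\begin{itemize}
\item[(A)] Both fields contain $\mu_\ell$ for a prime $\ell\neq p$. We put
$\Sigma=\Omega$ and $\Sigma'=\Omega'$.
\item[(B)] Both residue fields have $p$-rank at most $d<\infty$. We put $\Sigma=K(p)$
and $\Sigma'=K'(p)$.
\end{itemize}
In both cases, $\Sigma$ and $\Sigma'$ contain all the $p$-th roots of their elements.
For a finite extension $L$ of $K$ in $\Sigma$, put $\Gamma_L=\Gal(\Sigma/L)$, and
likewise over $K'$. Kummer theory gives
\begin{equation}\label{kummer}
H^1(\Gamma_L,\mu_{p^n})=L^\times/L^{\times p^n}.
\end{equation}
We fix an isomorphism $\alpha:\Gamma_K\to\Gamma_{K'}$, and again denote by $L'$ the fixed
field of $\alpha(\Gamma_L)$.

\begin{lem}\label{cyclo}
The isomorphism $\alpha$ is compatible with the $p$-adic cyclotomic characters.
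\end{lem}

\begin{proof}
Let $\chi$ be the cyclotomic character of $\Gamma=\Gamma_K$, and let $\chi'$ be the
pull-back of that of $\Gamma_{K'}$. Both are trivial modulo $p$. If they differ, there
are an integer $k\geq1$ and a non-zero $y\in H^1(\Gamma,\Fp)$ such that
$\chi'\equiv\chi\cdot(1+p^ky)$ modulo $p^{k+1}$. The modules $\Z/p^{k+1}(\chi)$ and
$\Z/p^{k+1}(\chi')$ are then extensions of the same module $B=\Z/p^k(\chi)$ by $\Fp$. Let
\[
\delta,\delta':H^1(\Gamma,B)\longrightarrow H^2(\Gamma,\Fp)
\]
be the connecting maps. Both vanish, by (\ref{kummer}) for $K$ and for $K'$.

Let $c$ be a cocycle with values in $B$, and let $\bar c$ be its reduction modulo $p$.
Lift $c$ to a cochain with values in $\Z/p^{k+1}$. Its coboundaries for the two actions
differ by $(\sigma,\rho)\mapsto p^ky(\sigma)\bar c(\rho)$. Hence
$y\cup\bar c=\delta'c-\delta c=0$. By (\ref{kummer}), every class in $H^1(\Gamma,\Fp)$
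is of the form $\bar c$. So every element of $K^\times$ is a norm from the cyclic
extension defined by $y$ (\cite{Se1}, XIV, \S1). This contradicts Lemma \ref{cyclic}.
\end{proof}

\begin{prop}\label{additive}
There is an additive homeomorphism $\Lambda:\widehat\Sigma\to\widehat{\Sigma'}$ such
that $\Lambda\sigma=\alpha(\sigma)\Lambda$ for all $\sigma\in\Gamma_K$.
\end{prop}

\begin{proof}
By Lemma \ref{cyclo}, we can choose an $\alpha$-equivariant isomorphism
$\varprojlim\mu_{p^n}(\Sigma)\simeq\varprojlim\mu_{p^n}(\Sigma')$. By (\ref{kummer}), it
induces isomorphisms $\alpha_L:A_L\to A_{L'}$. They are compatible with inclusions, norms
and the Galois action, since these correspond to restriction, corestriction and conjugation.

In case (A), let $\cE_L$ be the set of totally ramified elementary extensions of $L$, and
put $r=1$. In case (B), let $\cE_L$ be the set of all elementary extensions of $L$, and put
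$r=d+1$. These extensions lie in $\Sigma$, and $\cE_L$ is $r$-admissible. Define
$\cE_{L'}$ in the same way. Then $\alpha$ matches $\cE_L$ with $\cE_{L'}$. This is
Corollary \ref{total} in case (A), and is clear in case (B). Therefore $\alpha_L$ maps
$\cN_L(\cE_L)$ onto $\cN_{L'}(\cE_{L'})$.

By Proposition \ref{lattice}, the quotient $U_L^1/\cN_L(\cE_L)$ has finite exponent, and
likewise for $L'$. Hence $\alpha_L$ maps $\Q\otimes U_L^1$ onto $\Q\otimes U_{L'}^1$. The
logarithm identifies these groups with $L$ and $L'$. Passing to the limit over $L$, we
obtain an $\alpha$-equivariant additive bijection $\Lambda:\Sigma\to\Sigma'$.
Proposition \ref{lattice} also gives
\[
\Lambda(p^{3r+2}\co_L)\subset\co_{L'},\qquad
\Lambda^{-1}(p^{3r+2}\co_{L'})\subset\co_L .
\]
As $r$ does not depend on $L$, both $\Lambda$ and $\Lambda^{-1}$ are continuous.
So they extend to the completions.
\end{proof}

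\begin{prop}\label{ring}
There is a unique isomorphism of fields $\varphi:\Sigma\to\Sigma'$ such that
$\varphi\sigma=\alpha(\sigma)\varphi$ for all $\sigma\in\Gamma_K$. It preserves the
valuation rings.
\end{prop}

\begin{proof}
For $x\in\Sigma$, let $h_x$ be the multiplication by $x$ on $\widehat\Sigma$. The
continuous additive map $\Lambda h_x\Lambda^{-1}$ commutes with an open subgroup of
$\Gamma_{K'}$. By Proposition \ref{scalar}, it is the multiplication by an element
$\varphi(x)\in\Sigma'$. The map $\varphi$ is a ring homomorphism, and the same
construction for $\Lambda^{-1}$ gives its inverse. The identity
$h_{\sigma x}=\sigma h_x\sigma^{-1}$ shows that
$\varphi(\sigma x)=\alpha(\sigma)\varphi(x)$.

Since $\varphi(x)=\Lambda(x\Lambda^{-1}(1))$, the map $\varphi$ is a homeomorphism.
So it preserves the topologically nilpotent elements, hence the valuation rings.
Uniqueness follows from Corollary \ref{unique}.
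\end{proof}

\subsection{Proofs of \ref{main}, \ref{iff}, \ref{field} and \ref{prop-p}}\label{proofs}

Theorem \ref{prop-p} is case (B) of Proposition \ref{ring}. Indeed, $\varphi$ restricts to
an isomorphism of valued fields $K\to K'$, so it transports the ramification filtrations.

We prove Theorem \ref{field}. Choose a prime $\ell$ different from $p$ and from the
residue characteristic of $K'$. Choose a finite Galois extension $L/K$ so large that $L$
and $L'$ both satisfy the hypotheses of Section \ref{types}. By Corollary \ref{total}, $L'$
satisfies (H). Case (A) of Proposition \ref{ring} gives a unique isomorphism
$\varphi:\Omega\to\Omega'$ that is $\alpha$-equivariant for $G_L$. Let $g\in G_K$. Since
$G_L$ is normal in $G_K$, the isomorphism $\alpha(g)^{-1}\varphi g$ is also
$\alpha$-equivariant for $G_L$. So it equals $\varphi$. Thus $\varphi$ is equivariant for
$G_K$. It maps $K$ onto $K'$, and preserves the valuation rings.

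In Theorem \ref{main}, the image of $\alpha$ is $G_L$ for a finite separable extension
$L/K$, and one of $K'$ and $L$ satisfies (H). By Theorem \ref{field}, there is an
isomorphism of valued fields $K'\simeq L$ under which $\alpha$ becomes the inclusion
$G_L\subset G_K$. So $m$ is the ramification index of $L/K$. The theorem now follows from
\cite{AS}, Propositions 3.7 2) and 3.15 3), which are properties (i) and (ii) of the
Introduction.

In Corollary \ref{iff}, condition 1) implies 2) and 3) by Theorem \ref{main}. The converse
implications follow from Proposition \ref{moving} below. The inertia group is the absolute
Galois group of the completion $K_1$ of the maximal unramified extension of $K$. By Theorem
\ref{main} for $K_1$, it remains to see that the filtrations of $K$ and $K_1$ agree for
$a>0$. We check this on a finite Galois extension $L/K$. By (i) and (ii), we may replace
$K$ by its maximal unramified extension in $L$. Then $\co_L\otimes_{\co_K}\co_{K_1}$ is the
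valuation ring of $LK_1$, with the same uniformizer as $\co_L$. Hence the affinoids of
\cite{AS}, \S3, for $LK_1/K_1$ are obtained by base change from those for $L/K$. They have
the same geometric connected components. \hfill$\Box$

\appendix

\section{Automorphisms that move the filtrations}

The following construction exploits the freeness of the wild inertia group. For power
series fields over finite fields, this freeness underlies Koch's description of
$G_K$ \cite{Ko}.

\begin{prop}\label{moving}
Let $K$ be a local field of residue characteristic $p$. Assume either that $K$ has
characteristic $p$, or that $K$ has characteristic $0$, $F_K$ is algebraically closed and
$e_K>p$. Then $G_K$ has an automorphism that stabilizes neither $G_K^3$ nor $G^3_{K,\log}$.
\end{prop}

\begin{proof}
Put $G=G_K$. Let $P$ be the wild inertia group, $\Phi$ its Frattini subgroup, and $T=G/P$.
Both $G$ and $T$ have $p$-cohomological dimension at most $1$ (\cite{Se2}, II, \S2.2 and
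\S3.3). So $P$ is a free pro-$p$ group, and homomorphisms from $G$ or $T$ lift along
surjections with pro-$p$ kernel (\cite{Se2}, I, \S3.4 and \S4.2). In particular
$G/\Phi\simeq(P/\Phi)\rtimes T$.

We claim that every automorphism of the $T$-module $X=H^1(P,\Fp)$ is induced by an
automorphism of $G$. By duality, it gives an automorphism of $G/\Phi$ that is the identity
on $T$. Lift this to an endomorphism $\beta$ of $G$. Then $\beta$ maps $P$ to $P$ and is
bijective on $P/\Phi$. As $P$ is free, $\beta$ is bijective on $P$, hence on $G$.

Next we find characters $\psi_1,\psi_2:G\to\Fp$ that define totally ramified extensions with
breaks $1$ and $p+1$, and an automorphism of the $T$-module $X$ that sends $\psi_1|_P$ to
$\psi_2|_P$. In characteristic $0$, the characters exist by Lemma \ref{tower}. The order of
$T$ is prime to $p$, so $X^T=H^1(G,\Fp)$ is a direct summand of $X$. Hence every linear
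automorphism of $X^T$ extends to the $T$-module $X$.

In characteristic $p$, write $K=F((\pi))$, and let $F^s$ be a separable closure of $F$. Put
$\wp(x)=x^p-x$. Artin--Schreier theory over the maximal tame extension of $K$ gives a
decomposition of $T$-modules
\[
X=\bigoplus_\nu X_\nu,\qquad
X_\nu={\rm Coker}\Bigl(\wp\ \mbox{on}\ \bigoplus_{k\geq0}F^s\pi^{-\nu p^k}\Bigr),
\]
where $\nu$ runs over the positive rational numbers that are $p$-adic units. The map
$a\pi^{-p^k}\mapsto a\pi^{-(p+1)p^k}$ induces an isomorphism of $T$-modules
$X_1\simeq X_{p+1}$. We exchange these two summands, and take for $\psi_1$ and $\psi_2$ the
classes of $\pi^{-1}$ and $\pi^{-p-1}$.

In both cases, we obtain an automorphism $\beta$ of $G$ with $\psi_1\circ\beta=\psi_2$ on $P$.
By \cite{AS}, Proposition 6.7, $\psi_1$ vanishes on $G^3$ and $\psi_2$ does not vanish on
$G^{p+2}$. By \cite{AS}, Proposition 3.15 1), we have
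$G^{p+2}\subset G^4\subset G^3_{\log}\subset G^3\subset P$. So $\beta$ stabilizes neither
$G^3$ nor $G^3_{\log}$.
\end{proof}

\begin{rema}
Thus neither half of (H) can be omitted from Theorem \ref{main}. We do not decide whether
the filtration is intrinsic for an arbitrary local field of mixed characteristic with
perfect residue field. Nor do we know whether Theorem \ref{prop-p} holds for infinite $p$-rank.
\end{rema}

\begin{rema}
Theorem \ref{field} does not extend to surjections, even if both fields satisfy (H).
Every profinite group is a Galois group over some field $k$ of characteristic $p$ \cite{Wa}.
Apply this to $G_K$, and let $K'$ be a local field of characteristic $0$ with residue field
$k(t)$. We obtain a surjection $G_{K'}\to G_K$ that kills the inertia group. It is not
compatible with the cyclotomic characters, so it does not come from an embedding of fields.
\end{rema}

\begin{thebibliography}{99}

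\bibitem{AS} A. Abbes, T. Saito, \emph{Ramification of local fields with imperfect residue
fields}, Amer. J. Math. 124 (2002), 879--920.

\bibitem{AS2} A. Abbes, T. Saito, \emph{Ramification of local fields with imperfect residue
fields II}, Doc. Math., Extra Volume Kato (2003).

\bibitem{Ab} V. Abrashkin, \emph{On a local analogue of the Grothendieck conjecture},
Internat. J. Math. 11 (2000); \emph{Modified proof of a local analogue of the Grothendieck
conjecture}, J. Th\'eor. Nombres Bordeaux 22 (2010).

\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields. The Galois action},
J. Algebra 15 (1970).

\bibitem{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory},
Publ. Math. IH\'ES 128 (2018).

\bibitem{Fo} J.-M. Fontaine, \emph{Presque $C_p$-repr\'esentations},
Doc. Math., Extra Volume Kato (2003).

\bibitem{Hy} O. Hyodo, \emph{On the Hodge--Tate decomposition in the imperfect residue field
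case}, J. reine angew. Math. 365 (1986).

\bibitem{JR} M. Jarden, J. Ritter, \emph{On the characterization of local fields by their
absolute Galois groups}, J. Number Theory 11 (1979).

\bibitem{Ko} H. Koch, \emph{\"Uber die Galoissche Gruppe der algebraischen Abschlie{\ss}ung
eines Potenzreihenk\"orpers mit endlichem Konstantenk\"orper}, Math. Nachr. 35 (1967).

\bibitem{La} J. Labute, \emph{Classification of Demushkin groups}, Canad. J. Math. 19 (1967).

\bibitem{MR} B. Mazur, L. Roberts, \emph{Local Euler characteristics}, Invent. Math. 9 (1970).

\bibitem{MT} A. Minamide, S. Tsujimura, \emph{Anabelian group-theoretic properties of the
absolute Galois groups of discrete valuation fields}, J. Number Theory 239 (2022).

\bibitem{Mo} S. Mochizuki, \emph{A version of the Grothendieck conjecture for $p$-adic local
fields}, Internat. J. Math.  8 (1997), 499--506.

\bibitem{Mu} T. Murotani, \emph{A study on anabelian geometry of higher local fields},
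Int. J. Number Theory 19 (2023).

\bibitem{Sa1} T. Saito, \emph{Ramification of local fields with imperfect residue fields III},
Math. Ann. 352 (2012).

\bibitem{Sa2} T. Saito, \emph{Graded quotients of ramification groups of local fields with
imperfect residue fields}, Amer. J. Math. 145 (2023).

\bibitem{Sa3} T. Saito, \emph{A characterization of ramification groups of local fields with
imperfect residue fields}, arXiv:2004.03770.

\bibitem{Se1} J.-P. Serre, \emph{Corps locaux}, Hermann, 1968.

\bibitem{Se2} J.-P. Serre, \emph{Cohomologie galoisienne}, Lecture Notes in Math. 5,
fifth edition, Springer, 1994.

\bibitem{Ta} J. Tate, \emph{$p$-divisible groups}, in Proceedings of a Conference on Local
Fields (Driebergen, 1966), Springer, 1967, 158--183.

\bibitem{Wa} W. Waterhouse, \emph{Profinite groups are Galois groups},
Proc. Amer. Math. Soc. 42 (1974).

\bibitem{Xi} L. Xiao, \emph{On ramification filtrations and $p$-adic differential modules, I},
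Algebra Number Theory 4 (2010); \emph{On ramification filtrations and $p$-adic differential
equations, II}, Compositio Math. 148 (2012).

\end{thebibliography}

\end{document}
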